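\documentclass[12pt,leqno,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\abs[1]{\left|#1\right|}
\newcommand\av[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\re}{Re}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
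\newcommand{\sM}{{\mathscr M}}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\pp}{{\mathsf p}}
\newcommand{\am}{{\mathsf a}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bJ}{{\mathbf J}}

\begin{document}
\title{On two-dimensional globally dissipative Euler flows\\ up to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong Onsager conjecture in two space dimensions for all H\"older exponents $\beta<1/3$. More precisely, every smooth function on $\T^2\times[0,T]$ is the local energy defect of infinitely many $\cC^\beta$ solutions of the Euler equations with common initial data. Following Gebhard and Kolumb\'an we treat the energy density and its flux as unknowns of a linear system. The perturbations run through a loop of stationary planar flows which joins shear flows of different directions. Along this loop energy can be moved across streamlines without creating an error in the flux. As an application, the initial data admitting infinitely many locally conservative $\cC^\beta$ solutions on a fixed time interval are dense in the uniform topology.
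\end{abstract}

\section{Introduction}

This article concerns the incompressible Euler equations
\begin{equation}\label{eq:euler}
\partial_tv+\divv(v\otimes v)+\nabla p=0,\qquad \divv v=0
\end{equation}
on $\T^2\times[0,T]$, where $\T^2=(\R/2\pi\Z)^2$, together with the local energy balance
\begin{equation}\label{eq:energy}
\partial_t\frac{\abs{v}^2}{2}+\divv\left(\left(\frac{\abs{v}^2}{2}+p\right)v\right)=\mu .
\end{equation}
Solutions of class $\cC^\beta$ with $\beta>1/3$ have $\mu=0$, see Constantin, E, Titi \cite{CET} and Duchon, Robert \cite{DR}. For $\beta<1/3$ the total energy need not be conserved. In three dimensions this was proved by Isett \cite{I18}, and with decreasing energy by Buckmaster, De Lellis, Sz\'ekelyhidi, Vicol \cite{BDSV}, by the method originating in \cite{DS13}. The planar case needed a different idea and is due to Giri and Radu \cite{GR}; see also Giardi and Sz\'ekelyhidi \cite{GS}.

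These constructions do not control the sign of $\mu$. The strong Onsager conjecture asks for solutions of the same regularity with $\mu\le0$ and $\mu\neq0$. It was formulated by Isett \cite{I22} on $\T^3$ with the exponent $1/3$ itself, and is stated for exponents below $1/3$ in \cite{DK,GKN}. On $\T^3$ such solutions were found for $\beta<1/15$ in \cite{I22} and for $\beta<1/7$ by De Lellis and Kwon \cite{DK}. Giri, Kwon and Novack \cite{GKN} reached every exponent below $1/3$ in $L^3$-based Besov spaces, with a scheme that does not yield bounded solutions. They also explain why iterations in H\"older spaces are expected to stop at $1/4$.

The extension to two dimensions, where transversal Mikado flows necessarily intersect, is raised in \cite{I22}. There the available examples are the bounded solutions of De Lellis and Sz\'ekelyhidi \cite{DS10} and of Gebhard and Kolumb\'an \cite{GK}, and neither work addresses regularity. We show that in the plane every H\"older exponent below $1/3$ can be reached.

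The remainder of the introduction contains the results and relates the proof to earlier work. Section \ref{sec:loop} constructs the building blocks, Section \ref{sec:ci} carries out the iteration, and Section \ref{sec:density} proves the density of wild initial data.

\subsection{Globally dissipative solutions}

\begin{definition}
A \emph{weak solution} is a pair $(v,p)\in\cC^0(\T^2\times[0,T];\R^2\times\R)$ satisfying \eqref{eq:euler} in distributions. The distribution $\mu$ in \eqref{eq:energy} is its \emph{dissipation}. The solution is \emph{globally dissipative} if $\mu\le0$.
\end{definition}

We write $x^\perp=(-x_2,x_1)$ and $(\nabla v)_{ij}=\partial_jv_i$. Divergences of matrices are taken row by row. The space of traceless symmetric matrices is $\cS_0^{2\times2}$, and $R^\circ$ is the traceless part of $R$.

\subsection{The associated linear system}

Gebhard and Kolumb\'an write \eqref{eq:euler}, \eqref{eq:energy} as the linear system
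\begin{equation}\label{eq:linear}
\partial_tv+\divv\sigma+\nabla(e+p)=0,\qquad\divv v=0,\qquad\partial_te+\divv m=\mu
\end{equation}
with pointwise constraints. The dissipation $\mu$ is given, while the energy density $e$ and the flux $m$ are unknowns. Define a symmetric matrix $R$ and a vector $\varphi$ by
\[
\sigma+e\id=v\otimes v+R,\qquad m=(e+p)v+Rv+\varphi .
\]
Then the constraints read $R=0$, $\varphi=0$. It is shown in \cite[Section 2.3]{GK} that their relaxation is $R\geq0$, with no condition on $\varphi$. The proof starts from simple laminates, for which $R$ is a multiple of $n\otimes n$ and $\varphi$ is a multiple of $n$, for one unit vector $n$.

With $D_t=\partial_t+v\cdot\nabla$ we set
\[
\sM:=D_tv+\nabla p+\divv R,\qquad\sE:=\tfrac12D_t\tr R+R:\nabla v+\divv\varphi .
\]
For solenoidal $v$ the left-hand sides of the first and last equation in \eqref{eq:linear} are $\sM$ and $\sE+v\cdot\sM$. In these variables \eqref{eq:linear} is the dissipative Euler--Reynolds system of \cite{I22,DK}.

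\begin{definition}
A \emph{subsolution with dissipation} $\mu$ is a smooth tuple $(v,p,R,\varphi)$ with $\divv v=0$, $\sM=0$ and $\sE=\mu$.
\end{definition}

No sign is imposed on $R$, since a constant multiple of $\id$ can always be added. We use the linearity of \eqref{eq:linear} in the following form.

\begin{lemma}\label{lem:identity}
Let $\sM,\sE$ belong to $(v,p,R,\varphi)$ and $\sM',\sE'$ to $(v+w,p+\pi,R',\varphi')$, where $\divv v=\divv w=0$. Put
\[
S=w\otimes w+R'-R,\qquad j=\left(\tfrac12\abs{w}^2+\tfrac12\tr R'+\pi\right)w+R'w+\varphi'-\varphi .
\]
Then
\begin{align*}
\sM'-\sM&=D_tw+(\nabla v)w+\nabla\pi+\divv S,\\
\sE'-\sE+w\cdot(\sM'-\sM)&=\tfrac12D_t\tr S+S:\nabla v-w\cdot\divv R+\divv j .
\end{align*}
\end{lemma}
\begin{proof}
The first identity follows by expanding. Multiply it by $w$ and add
\[
\sE'-\sE=\tfrac12D_t\tr(R'-R)+(R'-R):\nabla v+R':\nabla w+\divv\left(\tfrac12(\tr R')w+\varphi'-\varphi\right).\qedhere
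\]
\end{proof}

\subsection{An existence theorem}

\begin{theorem}\label{thm:main}
Let $0<\beta<1/3$, $T>0$ and $\mu\in\cC^\infty(\T^2\times[0,T])$. There are uncountably many weak solutions of \eqref{eq:euler} with $v\in\cC^\beta(\T^2\times[0,T])$ which have the same initial data and the dissipation $\mu$. They can be chosen arbitrarily close in $\cC^0([0,T];H^{-1}(\T^2))$ to any smooth solenoidal field $\hat v$ whose spatial mean is constant in time.
\end{theorem}

\begin{remark}
a) For $\mu<0$ the solutions are globally dissipative and lose energy at every point. For $\mu=0$ they conserve energy locally.

\noindent b) A planar flow is also a flow on $\T^d$. Hence the exponent $1/7$ of \cite{DK} improves to $1/3$ in every dimension $d\geq3$ as well.

\noindent c) We make no claim about $\beta=1/3$. No larger exponent is possible if $\mu\ne0$.
\end{remark}

\subsection{Comparison to earlier schemes}

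Suppose that a wave $w$ of amplitude $a$ and frequency $\lambda$ is added to a flow with length scale $\ell$ and time scale $\tau$. Switching the wave on and off produces a stress $R'$ of size $a/(\lambda\tau)$, which is compatible with $\beta<1/3$. The work $R':\nabla w$ of this stress produces a flux error of size $a^2/(\lambda\tau)$. Errors of this size cause the restriction $\beta<1/4$ described in \cite{GKN}. We choose $R'$ such that its work cancels against the transport of $\frac12\tr R'$ by $w$. The remaining flux error has size $a^3/(\lambda\ell)$, which again allows $\beta<1/3$.

For a planar shear flow this cancellation prevents us from prescribing the amplitude or changing the profile. We therefore never switch the wave off. Its energy is an unknown, as in \cite{GK}, and only its shape is steered. The shape visits six skewed shear flows, which are smooth versions of the laminates of \cite{GK}. The times spent at them determine the mean stress and flux. In between, the shape passes through stationary flows with closed streamlines. The main work is to find such a path and to obtain the cancellation uniformly up to the shear flows.

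Several other ingredients have known origins. Using one building block at a time, and removing the resulting temporal oscillation with the linearized equations, is the idea of \cite{GR}, see also \cite{CL}. We apply it to the whole system \eqref{eq:linear}. Modulated stationary cell flows appear in \cite{MPP}, and approximate flow maps given by finite expansions in time in \cite{BSW}. Related bifurcations from shear flows are constructed in \cite{LZ,CZEW}. Solving underdetermined linear equations by differentiating the adjoint system goes back to Gromov \cite[Section 2.3.8]{Gr}. Non-uniqueness is obtained by branching the iteration, as in \cite{I22,DK}.

\subsection{A density result}

Wild initial data for bounded globally dissipative solutions are dense in $L^2(\T^2)$ by \cite{GK}. On $\T^3$, uniform density for $\beta<1/15$ and a time interval depending on the data is proved in \cite{I22}. In the plane we obtain the following.

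\begin{theorem}\label{thm:dense}
Let $0<\beta<1/3$ and $T>0$. The initial data which admit uncountably many weak solutions with $v\in\cC^\beta(\T^2\times[0,T])$ and $\mu=0$ are dense in the space of solenoidal $\cC^0(\T^2;\R^2)$ fields.
\end{theorem}

\section{A loop of stationary flows}\label{sec:loop}

A map is called \emph{Gevrey} if locally $\abs{D^nf}\le C^{n+1}(n!)^2$ for all $n$. This class contains partitions of unity. It is closed under products, composition, differentiation, integration, and division by a coordinate on whose zero set the function vanishes. We also use the Gevrey implicit function theorem \cite{HSS}: if a map between real Banach spaces satisfies the hypotheses of the usual implicit function theorem and is Gevrey, then the implicit function is Gevrey.

We apply this theorem to equations on $\T^2$ in Sobolev spaces which embed into $\cC^0$. If the data are Gevrey jointly in $y\in\T^2$ and some parameters, then so is the solution. To see this, translate the data by $y_0$, regard $y_0$ as a further parameter, and evaluate the solution at the origin.

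The mean over $y$ is denoted by $\av{\cdot}$. For an invertible matrix $F$ with rows $\xi_1,\xi_2$ let $\nabla_F=\xi_1\partial_{y_1}+\xi_2\partial_{y_2}$, and define $\divv_F$, $\Delta_F$ accordingly. The inverse $\Delta_F^{-1}$ acts on the mean-free part of a function. We set
\[
\cR_Ff=\nabla_Fg+(\nabla_Fg)^T-(\divv_Fg)\id,\qquad g=\Delta_F^{-1}f .
\]
This matrix is symmetric and traceless, and $\divv_F\cR_Ff=f-\av f$. Finally, $F_0$ is the matrix with rows $\frac14(-1,\sqrt{15})$ and $\frac14(-1,-\sqrt{15})$.

We consider Gevrey families $U(y,\pp)$, $P(y,\pp)$, $d(\pp)$, where the finite-dimensional parameter $\pp$ includes $F$, such that
\begin{equation}\label{eq:steady}
\begin{gathered}
(U-d)\cdot\nabla_FU+\nabla_FP=0,\qquad\divv_FU=0,\\
\av U=0,\qquad\av P=0,\qquad\langle\abs U^2\rangle=1 .
\end{gathered}
\end{equation}
Thus $U$ is stationary in a frame moving with velocity $d$. Its stress and flux are
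\[
\bS=\av{U\otimes U},\qquad\bJ=\av{\left(\tfrac12\abs U^2+P\right)U}.
\]
For a tangent vector $\dot\pp$ and $A\in\R^{2\times2}$ let
\[
G=\dot\pp\cdot\partial_\pp U+AU-\av{U\cdot AU}U .
\]
Note that $\av G=0$ and $\av{G\cdot U}=0$. We call the family \emph{balanced} if there are a symmetric matrix $r$ and a mean-free scalar $P'$, Gevrey in $(y,\pp)$ and linear in $(\dot\pp,A)$, with
\begin{equation}\label{eq:balanced}
G+\divv_Fr+\nabla_FP'=0,\qquad\tfrac12(U-d)\cdot\nabla_F\tr r+r:\nabla_FU=0 .
\end{equation}
This property is preserved under substitutions of the parameter. By a partition of unity it is local in $\pp$.

\begin{proposition}\label{prop:loop}
There is a balanced family with parameter $\pp=(s,F,\theta)$, where $s\in\R/\Z$, $F$ is near $F_0$ and $\theta$ is near $0$ in $\cS_0^{2\times2}\times\R^2$, with the following properties.
\begin{enumerate}[(i)]
\item $\int_0^1(\bS^\circ,\bJ)(s,F_0,\theta)\,ds=\theta$.
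\item There are open intervals $I_1,I_2$ such that $U,P,r,P'$ do not depend on $y_i$ for $s\in I_i$.
\item For $s\in I_2$ we have $U=W(y_1)\xi_1^\perp/\abs{\xi_1}$ with a fixed function $W\ne W(\cdot+\pi)$.
\end{enumerate}
\end{proposition}

\subsection{Absorbing energy sources}

We begin with shear flows. Let $n=\xi_1/\abs{\xi_1}$ and
\begin{equation}\label{eq:shear}
U=W(y_1)n^\perp,\qquad P=0,\qquad d\in\R n^\perp,
\end{equation}
where $W$ does not depend on $\pp$, $\av W=0$ and $\av{W^2}=1$. Then $G$ is a multiple of $W(y_1)n$, so $\cR_FG$ is a function of $y_1$ times $2n\otimes n-\id$. Hence
\begin{equation}\label{eq:shearsource}
\cR_FG:\nabla_FU=0,
\end{equation}
and \eqref{eq:balanced} holds with $r=-\cR_FG$, $P'=0$.

Next let $\Psi(y,\pp)$ be Gevrey with periodic, nonconstant gradient. We call $\Psi$ a \emph{stationary family} if $\nabla_F\Delta_F\Psi=\varpi\nabla_F\Psi$ for a periodic Gevrey function $\varpi$. Put
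\[
V=\nabla_F^\perp\Psi,\qquad E=\tfrac12\left(\nabla_FV+(\nabla_FV)^T\right),\qquad Z=V\cdot\nabla_F,\qquad H=E:\nabla_F^2 .
\]
The field $ZV$ is curl-free and mean-free, so it is a periodic gradient. After division by a common positive factor, $V-\av V$ and $-\av V$ therefore give $U$ and $d$ as in \eqref{eq:steady}.

A Gevrey function $h(y,\pp)$ is \emph{absorbable} if
\[
h=r_1:E+Zk,\qquad r_1=r_1^T,\qquad\divv_Fr_1=0
\]
with Gevrey $r_1,k$. The family is balanced if its \emph{source} $h=\cR_FG:E$ is absorbable for each $(\dot\pp,A)$ in a basis. Indeed, with $r_2=r_1-\cR_FG$ we can take
\[
r=r_2+\left(k-\tfrac12\tr r_2\right)\id
\]
and let $P'$ be the mean-free part of $\frac12\tr r_2-k$. The source has mean $-\av{G\cdot V}=0$.

Let $\cI$ be the left ideal generated by $Z$ and $H$ among the differential operators in $y$ with Gevrey coefficients. Its elements annihilate $1$ and $\Psi$, because $E:\nabla_F^2\Psi=0$. Since $\varpi V=\Delta_FV=2\divv_FE$ is solenoidal and $E$ is traceless, the adjoints of the generators are
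\[
Z^*=-Z,\qquad H^*f=Hf+Z(\varpi f)=-(\nabla_F^\perp\otimes\nabla_F^\perp f):E+Z(\varpi f).
\]
Consequently $L^*f$ is absorbable for every $L\in\cI$ and every Gevrey $f$.

\begin{lemma}\label{lem:elliptic}
Let $L_1,\dots,L_m$ be differential operators in $y$ of orders at most $3$, with coefficients Gevrey in $(y,\pp)$, which annihilate constants. Suppose that at $\pp=\pp_0$
\begin{enumerate}[(a)]
\item their principal symbols have no common real zero $\zeta\ne0$,
\item every smooth periodic solution of $L_1f=\dots=L_mf=0$ is of the form $c_0+c_1\Psi$,
\item $\av{\nabla_F\Psi\otimes\nabla_F\Psi}$ is not a multiple of $\id$.
\end{enumerate}
Then near $\pp_0$ every mean-free Gevrey function equals $\sum_jL_j^*f_j+r_0(\pp):E$ with Gevrey $f_j$ and symmetric Gevrey $r_0$.
\end{lemma}
\begin{proof}
After adding derivatives $\partial_{y_i}L_j$, $\partial_{y_i}\partial_{y_l}L_j$ of the operators of lower order to the list, the symbols of order $3$ have no common zero. Then
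\[
\mathcal Lf=\sum_jL_j^*L_jf+\av{fE}:E
\]
is a self-adjoint elliptic operator of order $6$ plus a symmetric operator of finite rank. Its values are mean-free. If $\mathcal Lf=0$ at $\pp_0$, then $f$ is smooth, $L_jf=0$ and $\av{fE}=0$. By (b), $f=c_0+c_1\Psi$. If $c_1\neq0$, then $\Psi$ is periodic and $\av{\Psi E}=0$. After an integration by parts this says that the symmetric part of $\langle\nabla_F\Psi\otimes\nabla_F^\perp\Psi\rangle$ vanishes, contrary to (c). Thus $\mathcal L$ is an isomorphism between the mean-free subspaces of $H^6$ and $L^2$. This persists near $\pp_0$, and $\mathcal L^{-1}$ maps Gevrey functions to Gevrey functions.
\end{proof}

Put $y_3=-2y_1-2y_2$ and $\xi_3=-2\xi_1-2\xi_2$. For $F=F_0$ the three $\xi_i$ are unit vectors and $\xi_1\cdot\xi_3=\xi_2\cdot\xi_3=-\frac14$. Moreover
\[
16\abs{m_1\xi_1+m_2\xi_2}^2=(m_1+m_2)^2+15(m_1-m_2)^2 .
\]
Hence the even functions in the kernel of $\Delta_{F_0}+1$ are exactly
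\[
\Psi_\alpha=\alpha_1\cos y_1+\alpha_2\cos y_2+\alpha_3\cos y_3,\qquad\alpha\in\R^3 .
\]

\begin{lemma}\label{lem:modes}
Let $(\alpha_1,\alpha_3)$ lie in a compact subset of $(0,\infty)^2$ and let $\abs{\alpha_2}$ be small, depending on this set. If a stationary family has $F=F_0$ and $\Psi=\Psi_\alpha$ at $\pp_0$, then it is balanced near $\pp_0$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:elliptic} to $Z$ and finitely many of the second order operators $H_0=H$, $H_{m+1}=[Z,H_m]$. All of them lie in $\cI$. Invertibility of $\mathcal L$ is an open condition on $\alpha$, so we may assume $\alpha_2=0$. Since $\xi_1,\xi_3$ are neither parallel nor orthogonal, (c) holds. For the same reason the Hessian $\pm\alpha_1\xi_1\otimes\xi_1\pm\alpha_3\xi_3\otimes\xi_3$ at a critical point is invertible and not a multiple of $\id$.

We claim that
\[
\abs{\nabla_F\Psi}^2=\alpha_1^2\sin^2y_1+\alpha_3^2\sin^2y_3-\tfrac12\alpha_1\alpha_3\sin y_1\sin y_3
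\]
is not constant along any nonstationary orbit of $Z$. We work on the quotient torus with coordinates $(y_1,y_3)$. An orbit violating the claim stays away from the critical points, so it is a closed component of a level set. As $\dot y_1$ is a nonzero multiple of $\sin y_3$, it meets the set $\sin y_1\sin y_3=0$. It is therefore invariant under one of the reflections $y_1\mapsto-y_1$, $y_3\mapsto-y_3$. These change the sign of the last term only, so $\sin y_1\sin y_3=0$ on the whole orbit. By analyticity one coordinate is constant along it, and then so is the other. This proves the claim.

Transport a covector along an orbit by $\dot\zeta=-(\nabla_FV)^T\zeta$. The principal symbol of $H_m$ is the $m$-th time derivative of $\zeta\cdot E\zeta=-\frac12\frac d{dt}\abs\zeta^2$. Suppose that these symbols and $V\cdot\zeta$ all vanish at some $(y,\zeta)$ with $\zeta\ne0$. By analyticity $\abs{\zeta(t)}$ is constant and $\zeta\cdot E\zeta\equiv0$. If $V(y)\ne0$, then $\zeta(t)$ is a fixed multiple of $\nabla_F\Psi$ along the orbit, contrary to the claim. If $V(y)=0$, then $E(y)\ne0$, so $\zeta(t)$ lies in a finite set and is constant. This contradicts the invertibility of $\nabla_FV(y)$. By compactness finitely many $H_m$ suffice for (a).

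A common solution $f$ solves an elliptic equation with analytic coefficients, so it is analytic. Near a point where $\nabla_F\Psi\cdot E\nabla_F\Psi\ne0$, the equation $Zf=0$ gives $f=g(\Psi)$, and $Hf=0$ gives $g''=0$. This proves (b).
\end{proof}

At a shear flow every function of $y_1$ is annihilated by $\cI$, so the argument degenerates. The next lemma shows that only one power of the distance to the shear flow is lost. Write $\partial_n=n\cdot\nabla_F$ and $\partial_\|=n^\perp\cdot\nabla_F$. The latter is a nonzero multiple of $\partial_{y_2}$.

\begin{lemma}\label{lem:degenerate}
Let $\Psi$ be a stationary family with $\pp=(\alpha,\pp')$, $\alpha\in\R$, which is independent of $y_2$ for $\alpha=0$. Evaluating at $\alpha=0$, define
\[
u=\partial_n\Psi,\qquad u'=\partial_nu,\qquad\vartheta=\partial_\alpha\partial_\|\Psi,\qquad\cW=u'\vartheta-u\,\partial_n\vartheta .
\]
Suppose that $\cW$ and $\partial_\|\cW$ have no common zero for $\pp'=\pp_0'$. Let $h$ be a mean-free Gevrey function with $\int h\,dy_2=0$ for $\alpha=0$. Then $h$ is absorbable near $(0,\pp_0')$.
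\end{lemma}
\begin{proof}
The hypothesis implies $u^2+u'^2>0$. We have
\[
Z=\Psi_n\partial_\|-\Psi_\|\partial_n,\qquad H=(\Psi_{nn}-\Psi_{\|\|})\partial_n\partial_\|-\Psi_{n\|}(\partial_n^2-\partial_\|^2),
\]
which reduce to $u\partial_\|$ and $u'\partial_n\partial_\|$ at $\alpha=0$. Consider the second order operators
\[
K_1=u'\partial_nZ-uH,\qquad K_2=[Z,H].
\]
At $\alpha=0$ they equal $u'^2\partial_\|$ and $-u'^2\partial_\|^2$. Since $\Psi_\|=\alpha\vartheta+O(\alpha^2)$, their coefficients of $\partial_n^2$ are $-\alpha\cW+O(\alpha^2)$ and $\alpha\partial_\|\cW+O(\alpha^2)$. Next let
\[
N_1=\frac{K_1+uZ}{u^2+u'^2},\qquad N_2=\frac{u\partial_nZ-u'Z+u'H}{u^2+u'^2},\qquad N_3=u'^2N_2+(u'^2)'N_1,
\]
where all functions multiply from the left. At $\alpha=0$ these equal $\partial_\|$, $\partial_n\partial_\|$ and $\partial_n\circ u'^2\partial_\|$. The following elements of $\cI$ therefore vanish at $\alpha=0$ and define operators $L_j$ with Gevrey coefficients:
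\[
\alpha L_1=\partial_nK_1-N_3,\qquad\alpha L_2=\partial_nK_2+\partial_\|N_3,\qquad\alpha L_3=uK_1-u'^2Z .
\]
By continuity the $L_j$ annihilate $1$ and $\Psi$ also at $\alpha=0$. There $L_1,L_2$ have order $3$, with coefficients $-\cW$, $\partial_\|\cW$ of $\partial_n^3$. The operator $L_3$ has order $2$, with coefficient $-u\cW$ of $\partial_n^2$.

We check Lemma \ref{lem:elliptic} for $Z,K_2,L_1,L_2,L_3$ at $(0,\pp_0')$. The symbols of $Z$ and $K_2$ vanish together only for $\zeta\in\R n$, and those of $L_1,L_2$ exclude this direction. This is (a), and (c) is clear. If $f$ is a common solution, then $Zf=0$ gives $f=f(y_1)$. Fix $y_2$ and an interval of values $y_1$ on which $u\cW\neq0$. There $L_3f=0$ is a regular ordinary differential equation of second order, so $f=c_0+c_1\Psi$ on the interval. Near any $y_1$ one of $L_1f=0$, $L_2f=0$ is a regular equation of third order. The identity thus extends to all $y_1$, which is (b).

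By assumption $h|_{\alpha=0}=\partial_\|f_0$ with $f_0$ Gevrey. Hence $h+N_1^*f_0=\alpha h_1$ with $h_1$ Gevrey and mean-free. Represent $h_1$ by Lemma \ref{lem:elliptic}. Since $\alpha L_j\in\cI$, the function $\alpha h_1$ is absorbable, and so is $h$.
\end{proof}

\subsection{Leaving a shear flow}

Bifurcation from a shear flow requires a resonance between its profile and $F$. The matrix $F$ will be changed by the background flow, whereas \eqref{eq:shearsource} needs a fixed profile. We therefore keep the resonance by adjusting the speed of the bifurcating wave.

\begin{lemma}\label{lem:leave}
Let the rows of $\bar F$ be unit vectors with scalar product $-\frac14$. There are $\alpha_0\in(0,1)$ and a Gevrey function $W$ with $\av{W^3}\ne0$, $W\neq W(\cdot+\pi)$, both independent of $\bar F$, and a balanced stationary family with parameters $s\in[0,1]$ and $F$ near $\bar F$, such that:
\begin{enumerate}[(i)]
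\item For $s=0$ the family has the form \eqref{eq:shear}.
\item For $s=1$ the function $\Psi$ is periodic and even, and $\Delta_F\Psi+\Psi=g(\Psi,F)$ with a Gevrey function $g$. If in addition $F=\bar F$, then $g=0$ and $\Psi=\cos y_1+\alpha_0\cos y_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
All such $\bar F$ differ by an isometry of the plane, so it suffices to treat one of them.

\textbf{Step 1.} \emph{The profiles.} Let $0\le\chi_\delta\le1$ be an even, $\pi$-periodic Gevrey function which equals $1$ near $\pi\Z$ and is supported within distance $\delta$ of $\pi\Z$. For $\varsigma\in[0,1]$ let $u_\varsigma$ be the odd $2\pi$-periodic solution of
\[
u_\varsigma''=(1-\varsigma\chi_\delta)\sin y_1 .
\]
Fix a periodic Gevrey function $\chi\ge0$, $\chi\neq0$, supported in $(1,2)+2\pi\Z$, and put
\[
u=u_\varsigma+\kappa\big(\chi(y_1)-\chi(-y_1)\big)+\iota\chi(y_1)+c,\qquad Q=-\frac{u''}u,\qquad\Psi_0=1+\int_0^{y_1}u .
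\]
Here $\kappa$ is small. We allow $(\iota,c)\ne0$ only if $\varsigma=1$, and then $(\iota,c)$ is small depending on $\delta$. The profile $u$ has two simple zeros per period. Near each of them it is analytic and odd about the zero, and it is affine there if $\varsigma=1$. As $\delta,\kappa\to0$ we have $u\to-\sin$ in $\cC^2$ and $Q\to1$ in $L^2$, uniformly in $\varsigma$. For the last point note that $u_\varsigma/\sin\to-1$ uniformly.

Locally $\Psi_0''=\Omega(\Psi_0)$ with a Gevrey function $\Omega$. This is clear where $u\ne0$. Near a zero $y_*$ both $\Psi_0$ and $\Psi_0''$ are analytic functions of $(y_1-y_*)^2$, the first with nonzero derivative, and we take $\Omega$ analytic. For small $\abs z$ the formula $N(y_1,z)=\Omega(\Psi_0(y_1)+z)$ then defines one function, periodic in $y_1$ and Gevrey in all variables and parameters. It satisfies
\begin{equation}\label{eq:N}
\partial_{y_1}N=u\,\partial_zN,\qquad N(y_1,0)=u',\qquad\partial_zN(y_1,0)=-Q .
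\end{equation}

\textbf{Step 2.} \emph{Reduction to one equation.} We seek $\Psi=\Psi_0+\psi$ and $\Gamma\in\R$ with
\begin{equation}\label{eq:bif}
\Delta_F\Psi-\Gamma N(y_1,\psi)=0 .
\end{equation}
By \eqref{eq:N} this gives a stationary family with $\varpi=\Gamma\partial_zN$. The kernel of $\Delta_{\bar F}+1$ is spanned by $\cos y_i$, $\sin y_i$, $i=1,2$. Write $\psi=\alpha\cos y_2+\tilde\psi$ with $\tilde\psi\in H^2$ orthogonal to this kernel. For $\alpha=0$, \eqref{eq:bif} is solved by $\tilde\psi=0$, $\Gamma=\abs{\xi_1}^2$.

At $\bar F$ the linearization in $(\tilde\psi,\Gamma)$ is $(\Delta_{\bar F}+Q)\tilde\psi-\Gamma u'$. It is an isomorphism onto $L^2$ modulo $\sin y_1,\sin y_2,\cos y_2$, because this is true for $Q=1$, $u'=-\cos y_1$. The implicit function theorem gives $\tilde\psi,\Gamma$ for which the left-hand side of \eqref{eq:bif} equals
\[
B_1\sin y_1+B_2\sin y_2+\alpha B\cos y_2 ,
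\]
with $B_1,B_2,B$ Gevrey in the parameters. By \eqref{eq:N}, $N(y_1,\psi)\nabla_y\Psi$ is the gradient of the periodic function $\frac12u^2+\int_0^\psi N(y_1,z)\,dz$. Also $\av{\Delta_F\Psi\,\nabla_y\Psi}=0$. Testing with $\nabla_y\Psi$ therefore gives $B_1\av{u\sin y_1}=0$ and $\alpha B_2=0$. Hence $B_1=B_2=0$, and it remains to solve $B=0$. The translation $y_2\mapsto y_2+\pi$ shows that $B$ is even in $\alpha$.

At $\alpha=0$, $F=\bar F$, uniqueness in the linearized problem gives $\partial_\alpha\psi=\re(\phi(y_1)e^{iy_2})$, where
\[
\phi''-\tfrac i2\phi'+(Q-1)\phi=B,\qquad\av\phi=1 .
\]
This is the Euler--Lagrange equation of the coercive problem
\begin{equation}\label{eq:min}
-B=\min_{\av\phi=1}\Big(\sum_{m\in\Z}\left(m^2-\tfrac m2\right)\abs{\phi_m}^2-\av{(Q-1)\abs\phi^2}\Big),
\end{equation}
where $\phi_m$ are the Fourier coefficients. Both $\phi\in H^2$ and $B$ are analytic functions of $Q\in L^2$ near $1$. At $Q=1$ we have $\phi=1$ and $B=0$, and the derivative of $B$ is $\dot Q\mapsto\langle\dot Q\rangle$.

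For $\varsigma=\kappa=0$ and $\dot u=\chi(y_1)-\chi(-y_1)$ this yields
\[
\partial_\kappa B=\av{\frac{\dot u''+\dot u}{\sin y_1}}=\av{\frac{2\dot u}{\sin^3y_1}}>0 .
\]
As $\delta\to0$, the functions $Q$ and $\partial_\kappa Q$ converge in $L^2$ to their values at $\varsigma=0$, uniformly in $\varsigma$ and small $\kappa$. We fix $\delta$ small. Then $B=0$ has a unique small solution
\[
\kappa=K(\alpha,F,\varsigma,\iota,c)
\]
for $(\alpha,F)$ near $(0,\bar F)$. It is Gevrey and even in $\alpha$. This solves \eqref{eq:bif}.

The resulting family satisfies the hypothesis of Lemma \ref{lem:degenerate} at $F=\bar F$. Indeed, $\cW$ is a nonzero multiple of
\[
\re\Big(ie^{iy_2}\big(u'\phi-u\phi'+\tfrac i4u\phi\big)\Big).
\]
For small $\delta$ the inner bracket is uniformly close to $-\cos y_1-\frac i4\sin y_1$, which has no zero.

\textbf{Step 3.} \emph{Fixing the profile.} We claim that $c\mapsto K(0,\bar F,1,0,c)$ is not constant on any neighbourhood of $0$. Otherwise, with $u$ the profile for $c=0$, we would have $B=0$ for all the potentials $Q_c=-u''/(u+c)$ with $c$ small. Now $Q_0\ge0$, and $Q_0$ vanishes near the zeros of $u$. Hence
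\[
Q_c+Q_{-c}-2Q_0=\frac{2c^2Q_0}{u^2-c^2}\ge0,
\]
and this function is not identically zero for $c\ne0$. Inserting the minimizer for $Q_0$ into \eqref{eq:min} for $Q_c$ and $Q_{-c}$ and adding gives a contradiction.

Choose a small $c_0$ at which $\partial_cK\ne0$, and then a small $\iota_0>0$ for which this remains true. There is a Gevrey function $c(F)$ with $c(\bar F)=c_0$ such that $K(0,F,1,\iota_0,c(F))$ is constant. For these parameters $u-\av u$ does not depend on $F$. Let $W$ be its normalization. It is close to $-\sqrt2\sin$, so $W\ne W(\cdot+\pi)$. The third moment of $u-\av u$ vanishes for $\iota=0$. Its $\iota$-derivative there is $3\langle\chi(u-c)^2\rangle-3\av\chi\langle(u-c)^2\rangle$, which is positive because $\sin^2>\frac12$ on $[1,2]$. Thus $\av{W^3}\ne0$.

\textbf{Step 4.} \emph{The path.} First keep $(\varsigma,\iota,c)=(1,\iota_0,c(F))$ and consider the family with parameters $(\alpha,F)$. At $\alpha=0$ the contributions of $\dot F$ and $A$ to the source vanish by \eqref{eq:shearsource}. The contribution of $\dot\alpha$ changes sign under $y_2\mapsto y_2+\pi$. By Lemma \ref{lem:degenerate} this family is balanced near $(0,\bar F)$. We let $\alpha$ increase from $0$ to a small $\alpha_0$.

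Then we keep $\alpha=\alpha_0$, move $(\iota,c)$ linearly to $0$, and afterwards move $\varsigma$ to $0$. Lemma \ref{lem:degenerate} applies to $\alpha$ times the source. By compactness these two pieces are balanced if $\alpha_0$ is small. We parametrize each piece so that it is constant in $s$ near its ends.

At the end $u$ is odd. So $\Psi_0$ is even and periodic, and one function $\Omega$ serves for all $y_1$. By uniqueness $\psi$ is even. Take $g(z,F)=\Gamma\Omega(z)+z$, cut off outside a neighbourhood of the range of $\Psi$. For $F=\bar F$ the solution is $\kappa=0$, $\Gamma=1$, $\psi=\alpha_0\cos y_2$, and $\Omega(z)=-z$. This proves (ii).
\end{proof}

\subsection{Changing the direction}

The map $y\mapsto(y_1,y_3)$ is a finite covering of tori. On functions of $(y_1,y_3)$ we have $\nabla_F=\xi_1\partial_{y_1}+\xi_3\partial_{y_3}$. So for $F$ near $F_0$, Lemma \ref{lem:leave} applies to both ordered pairs $(y_1,y_3)$ and $(y_3,y_1)$. At $F_0$ the two paths end at $\Psi_\alpha$ with $\alpha=(1,0,\alpha_0)$ and $\alpha=(\alpha_0,0,1)$.

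\begin{lemma}\label{lem:turn}
The endpoints of these two paths are joined by a balanced stationary family with parameters $s\in[0,1]$ and $F$ near $F_0$.
\end{lemma}
\begin{proof}
Join the two values of $\alpha$ by a Gevrey path with $\alpha_1,\alpha_3\in[\alpha_0,1]$ and $0\le\alpha_2<\alpha_0$. We require that $\alpha_2$ vanishes near the ends, is positive whenever $\alpha_1=\alpha_3$, and is so small that Lemma \ref{lem:modes} applies. Among even functions we solve
\begin{equation}\label{eq:middle}
\Delta_F\Psi+\Psi+\sum_{m\in\{1,3,4,5\}}\Gamma_m\Psi^m-g(\Psi,s,F)=0,
\end{equation}
where the Gevrey function $g$ vanishes for $F=F_0$ and is chosen below.

Write $\Psi=\Psi_\alpha+\tilde\Psi$ with $\tilde\Psi$ orthogonal to the three modes. The implicit function theorem determines $\tilde\Psi$ and leaves three equations $B_i=0$. Here $B_i$ is the mean of the left-hand side of \eqref{eq:middle} times $\cos y_i$. The translation $y_2\mapsto y_2+\pi$ shows that $B_2$ is odd in $\alpha_2$, so all quotients $B_i/\alpha_i$ are Gevrey. They vanish at $F=F_0$, $\Gamma=0$, and there
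\[
\partial_{\Gamma_m}\frac{B_i}{\alpha_i}=\frac2{m+1}\,\frac{\partial\av{\Psi_\alpha^{m+1}}}{\partial t_i},\qquad t_i=\alpha_i^2 .
\]

We show that this matrix has rank $3$ along the path. The integer relations between $y_1,y_2,y_3$ are the multiples of $(2,2,1)$. Hence $\av{\Psi_\alpha^5}=\frac{15}8t_1t_2t_3^{1/2}$, and the moments of order $2,4,6$ are those for independent phases. The corresponding cumulants are $\frac12\sum t_i$, $-\frac38\sum t_i^2$ and $\frac54\sum t_i^3$. Their differentials are independent if the $t_i$ are distinct. Otherwise $t_1=t_3>t_2>0$, and their common kernel is spanned by $(1,0,-1)$. The derivative of $t_1t_2t_3^{1/2}$ in this direction is not zero.

We restrict $\Gamma$ to the orthogonal complement of the kernel of this matrix. Let $\alpha(s,F)$ extend the path, and let $b(s,F)$ vanish for $F=F_0$, both Gevrey. Then the system
\[
B_1=0,\qquad B_2/\alpha_2=b,\qquad B_3=0
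\]
has a unique small solution $\Gamma(s,F)$. It solves \eqref{eq:middle} provided $b\alpha_2=0$.

By Lemma \ref{lem:leave}(ii), each given endpoint solves \eqref{eq:middle} with $\Gamma=0$, with its own function $g$, and with its own coefficients $\alpha(F)$, where $\alpha_2=0$. At $s=0,1$ we take these $g$ and $\alpha$, and let $b$ be the corresponding value of $B_2/\alpha_2$. In between we interpolate, with $b$ supported where $\alpha_2=0$. By uniqueness the family has the given endpoints. It is balanced by Lemma \ref{lem:modes}.
\end{proof}

\subsection{Closing the loop}

\begin{proof}[Proof of Proposition \ref{prop:loop}]
Replacing $\Psi(y)$ by $\Psi(-y)$ preserves \eqref{eq:steady} and \eqref{eq:balanced}. It fixes the even endpoint in Lemma \ref{lem:leave} and replaces $W(y_1)$ by $-W(-y_1)$. Also, Lemma \ref{lem:turn} holds with the indices $1$ and $2$ exchanged. We thus obtain a closed path which rests for an interval of time at each of the six shear flows
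\[
\pm W(\pm y_i)\,\xi_i^\perp/\abs{\xi_i},\qquad i=1,2,3 .
\]
During a rest we interpolate between the two adjacent values of $d$, both parallel to $\xi_i^\perp$. The pairs $(r,P')$ are patched by a partition of unity. In the middle of each rest we use $r=-\cR_FG$, $P'=0$, which depend on $y_i$ only.

At $F_0$ the values of $(\bS^\circ,\bJ)$ at the six shear flows are
\[
\left(-(\xi_i\otimes\xi_i)^\circ,\ \pm\tfrac12\av{W^3}\xi_i^\perp\right).
\]
They span $\cS_0^{2\times2}\times\R^2$. They also have a vanishing combination with positive weights, since $\xi_1\otimes\xi_1+\xi_2\otimes\xi_2+\frac74\xi_3\otimes\xi_3=\frac{15}8\id$. So $0$ is an interior point of their convex hull.

Denote the parameter of the path by $s'\in\R/\Z$. Let $\rho_1,\dots,\rho_6$ be Gevrey probability densities supported in the six rests. For small $\varepsilon>0$ and small $\theta$ there are positive affine functions $t_j(\theta)$ such that $\rho=\varepsilon+\sum t_j(\theta)\rho_j$ is a probability density with $\int(\bS^\circ,\bJ)(s',F_0)\rho\,ds'=\theta$. We reparametrize by $s=\int_0^{s'}\rho$. This gives (i). For small $\theta$, a fixed interval $I_2$ is mapped into the middle of the rest at $W(y_1)$, and a fixed interval $I_1$ into the middle of the rest at $W(y_2)$. This gives (ii) and (iii).
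\end{proof}

\section{Convex integration along the loop}\label{sec:ci}

From Section \ref{sec:loop} we keep only Proposition \ref{prop:loop} and the notation preceding it.

\subsection{Estimates along vector fields}

We propagate bounds on all derivatives, so that the subsolutions never have to be mollified. A \emph{frame} $\cX$ is a finite family of vector fields. For a number $B>0$ we write $f=O(B)$ in $\cX$ if
\begin{equation}\label{eq:O}
\abs{X_1\cdots X_nf}\le C^{n+1}(n!)^2B\quad\text{for all }n\ge0\text{ and }X_1,\dots,X_n\in\cX .
\end{equation}
In the next two lemmas the constants in the conclusions depend only on those in the hypotheses, on the sizes of the frames and on $T$.

\begin{lemma}\label{lem:calculus}
\begin{enumerate}[(i)]
\item If $f=O(B)$ and $g=O(B')$, then $fg=O(BB')$ and $Xf=O(B)$ for $X\in\cX$.
\item If $Xf=O(1)$ for all $X\in\cX$, and $\abs{D^kg}\le C^{k+1}(k!)^2$ on the range of $f$ for all $k$, then $g(f)=O(1)$.
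\item If the members of a frame $\mathcal Y$ are combinations of those of $\cX$ with coefficients $O(1)$ in $\cX$, then $f=O(B)$ in $\cX$ implies $f=O(B)$ in $\mathcal Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the Leibniz rule and $(n+1)^2\le4^n$.

In (ii) the chain rule gives a sum over the partitions of $\{1,\dots,n\}$. A partition with block sizes $n_1,\dots,n_k$ contributes at most $C^{3n+1}(k!\prod n_l!)^2$. We have $k!\prod n_l!\le n!$, and the sum of $k!\prod n_l!$ over all partitions is $2^{n-1}n!$.

In (iii) we expand a word of length $n$. There are $\abs\cX^n$ choices of fields from $\cX$, and each field falls on $f$ or on a coefficient to its right. If the $n+1$ factors receive $n_0,\dots,n_n$ derivatives, the term is at most $C^{2n+1}B\,n!\prod n_l!$. By induction the sum of $\prod n_l!$ over all assignments is $1\cdot3\cdots(2n-1)\le2^nn!$.
\end{proof}

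For a solenoidal $v$ and $0<\ell,\tau\le\frac12$ let $\cX(v,\ell,\tau)=(\ell\partial_{x_1},\ell\partial_{x_2},\tau D_t)$. We may add derivatives in further variables on which $v$ does not depend. Let $\cR$ be the operator $\cR_{\id}$ acting in $x$.

\begin{lemma}\label{lem:nonlocal}
Suppose that $\nabla v=O(1/\tau)$ in $\cX(v,\ell,\tau)$. In this frame the following holds.
\begin{enumerate}[(i)]
\item If $f=O(B)$, then $\nabla\Delta^{-1}f=O(B)$ and $\nabla^2\Delta^{-1}f=O(B\log(1/\ell))$.
\item Let $\int v\,dx$ be constant, and let $(v,p,R,\varphi)$ satisfy $\sM=O(\tau B)$, $\sE-\mu=O(B)$. Then changing $R$ and $\varphi$ by $O(B)$ gives a subsolution with dissipation $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\in\R^2$ we have
\[
h\cdot\nabla(\tau D_tg)=\big(\tau D_t+\tau(\nabla v)h\cdot\nabla_h\big)(h\cdot\nabla g).
\]
Lemma \ref{lem:calculus}(iii) on $\abs h\le1$ therefore shows that $X_1\cdots X_nx$ has Lipschitz constant at most $C^{n+1}(n!)^2$ in $x$. Let $\hat X$ be the field which acts as $X$ on both $x$ and $x'$, at a common time. Then
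\[
|\hat X_1\cdots\hat X_n(x-x')|\le C^{n+1}(n!)^2\abs{x-x'} .
\]
Let $K$ be a smooth kernel with $\abs{D^kK(z)}\le C^{k+1}(k!)^2\abs z^{-k}K_0(z)$, where $\abs z$ is the distance to $2\pi\Z^2$. The proof of Lemma \ref{lem:calculus}(ii) bounds $\hat X_1\cdots\hat X_nK(x-x')$ by $C^{n+1}(n!)^2K_0(x-x')$. Since $v$ is solenoidal,
\[
X(K*f)=\int\hat X\big(K(x-x')f(x')\big)\,dx',
\]
and likewise for words. Hence $K*f=O(B\|K_0\|_{L^1})$.

The kernel of $\nabla\Delta^{-1}$ satisfies these bounds with $K_0=\abs z^{-1}$. A dyadic Gevrey partition gives the first estimate in (i). For the second, let the additional derivative fall on $f$ in the pieces with $\abs z\le\ell$, and on the kernel in the others.

For (ii) note that $\sM$ is mean-free. Subtract $\cR\sM$ from $R$. After this $\sM=0$, and still $h:=\mu-\sE=O(B)$. The spatial mean $\bar h$ of $h$ is $O(B)$, by the case of a constant kernel. Add $\nabla\Delta^{-1}h$ to $\varphi$ and $\big(\int_0^t\bar h\big)\id$ to $R$.
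\end{proof}

\subsection{The inductive step}

Fix $\frac14<\beta<\frac13$. It suffices to construct solutions which lie in $\cC^{\beta'}$ for all $\beta'<\beta$. Choose $b>1$ and $\gamma>0$ with
\begin{equation}\label{eq:b}
b(3\beta+9\gamma)\le1 .
\end{equation}
For a small $\ell_0>0$ and a constant $1\le a_*\le\ell_0^{-b^2\beta}$ define
\[
\ell_q=\ell_0^{b^q},\qquad a_q=a_*\ell_q^\beta,\qquad\tau_q=\ell_q/a_q,\qquad\eta_q=(\ell_{q+1}/\ell_q)^\gamma .
\]
Then $a_q\le\ell_q^{-1/2}$ and $\ell_q^{3/2}\le\tau_q\le\ell_q^{2/3}$. From now on no constant depends on $q$, $\ell_0$ or $a_*$.

Extend $\mu$ smoothly in time. Let $\mu_q=\mu*\rho_q$, where $\rho_q$ is a compactly supported Gevrey kernel on $\R^3$, rescaled to length $\tau_q^{1/2}$. We require integral $1$ and vanishing moments of orders $1$ to $5$. Then $\abs{\mu-\mu_q}\le C\ell_q^2$. Using $\mu_{q+1}-\mu_q=(\mu-\mu_q)*\rho_{q+1}-(\mu-\mu_{q+1})*\rho_q$ we obtain
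\begin{equation}\label{eq:mu}
\mu_q=O(1)\text{ in }\tau_q^{1/2}\nabla_{x,t},\qquad\mu_{q+1}-\mu_q=O(\ell_q^2)\text{ in }\tau_{q+1}^{1/2}\nabla_{x,t}.
\end{equation}

A subsolution with dissipation $\mu_q$ is \emph{of level} $q$ if, in $\cX(v,\ell_q,\tau_q)$ and with $C=1$ in \eqref{eq:O},
\begin{equation}\label{eq:level}
v=O(\tau_q^{-1/2}),\quad\nabla v=O(\tau_q^{-1}),\quad R=O(\eta_q^3a_{q+1}^2),\quad\varphi=O(\eta_q^3a_{q+1}^3).
\end{equation}

\begin{proposition}\label{prop:step}
Let $\ell_0$ be sufficiently small. To every subsolution $(v,p,R,\varphi)$ of level $q$ and every $\varepsilon\in\{0,1\}$ one can assign a subsolution $(v',p',R',\varphi')$ of level $q+1$ such that:
\begin{enumerate}[(i)]
\item $v'-v=O(a_{q+1})$ and $p'-p=O(a_{q+1}^2/\eta_q)$ in $\cX(v',\ell_{q+1},\tau_{q+1})$. Moreover $v'-v=\nabla^\perp g$ with a periodic $g$ and $\abs g\le C\ell_q^{1/2}$.
\item The restriction of the new tuple to $t\le T/3$ depends only on that of the old tuple, and not on $\varepsilon$.
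\item The velocities for $\varepsilon=0$ and $\varepsilon=1$ have uniform distance at least $a_{q+1}/C$.
\end{enumerate}
\end{proposition}

The proof fills the next two subsections. Abbreviate $\ell=\ell_q$, $\tau=\tau_q$, $\eta=\eta_q$, $a=a_{q+1}$ and $\Lambda=\ell_q/\ell_{q+1}$. The spatial and temporal frequencies and two small ratios are
\[
\lambda=\frac\eta{\ell_{q+1}},\qquad\nu=\frac1{\eta^4\tau},\qquad\omega=\frac1{\lambda\ell}=\Lambda^{\gamma-1},\qquad\delta=\frac\nu{\lambda a}=\Lambda^{5\gamma+\beta-1}.
\]
For small $\ell_0$, \eqref{eq:b} implies
\begin{gather}
\frac{a\tau}\ell\le\eta,\quad\log\frac1\ell\le\frac1\eta,\quad\delta^2\le\omega\le\delta\le\eta^3,\quad\ell^{1/3}\le a\le\tau^{-1/2},\label{eq:par1}\\
\lambda^{-1}\le\delta a^2\le\eta\,\eta_{q+1}^3a_{q+2}^2,\qquad\lambda^{-1}\le\omega a^3\le\eta\,\eta_{q+1}^3a_{q+2}^3 .\label{eq:par2}
\end{gather}
The two upper bounds in \eqref{eq:par2} amount to $\beta+6\gamma+b(2\beta+3\gamma)\le1$ and $2\gamma+3b(\beta+\gamma)\le1$.

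Let $M$ be a large integer. We write $f\approx0$ if $f=O(\lambda^K\eta^M)$ for some absolute constant $K$. All the scales above and their inverses are bounded by absolute powers of $\lambda$, and $\eta\le\lambda^{-\gamma(b-1)/b}$. So we can fix $M$, depending only on $b$ and $\gamma$, such that the finitely many terms $\approx0$ below are $O(\lambda^{-10})$. Constants may depend on $M$, and $\ell_0$ is chosen last.

\subsection{The averaged equations}

Add $\frac12a^2\id$ to $R$, which leaves $\sM$ and $\sE$ unchanged. We work with functions of $(x,t,s,y)$, $s\in\R/\Z$, in the frame
\[
\cX=(\ell\nabla_x,\ \tau D_t,\ \partial_s,\ \nabla_y).
\]
The variable $s$ will be set equal to $\nu t$, so the time derivative in $\sM$ and $\sE$ is now $\partial_t+\nu\partial_s$. The mean over $s$ is denoted by $[\cdot]$, and $\partial_s^{-1}$ is the mean-free primitive.

Integration in $s$ or $y$ preserves bounds in $\cX$. So do $\Delta_F^{-1}$ and $\cR_F$ if $F=F(x,t,s)$ satisfies $F-F_0=O(\eta)$. Indeed, $\Delta_F^{-1}$ commutes with $\nabla_y$ and is an analytic function of $F$ with values in the operators on $L^2_y$. The proof of Lemma \ref{lem:calculus}(i),(ii) gives the bounds in $L^2_y$, and the Sobolev embedding makes them pointwise.

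The unknown is a function $z=(z_1,\dots,z_6)$ of $(x,t,s)$ with values in $\cS_0^{2\times2}\times\R^2\times\R\times\R^2\times\R\times\R$ and $[z_5]=[z_6]=0$. The statement $z=O(B)$ is meant to include $\nabla z_4=O(B)$. Given $z=O(1)$ we define a mean flow and a wave.

\textbf{The mean flow.} Put
\begin{gather*}
\theta=\left(a^{-2}R^\circ-\eta[z_1],\ a^{-3}\varphi-\eta[z_2]\right)=O(\eta),\\
\tilde\sigma=a^2\big(\bS^\circ(s,F_0,\theta)+\eta z_1\big)-R^\circ,\qquad j=a^3\big(\bJ(s,F_0,\theta)+\eta z_2\big)-\varphi .
\end{gather*}
Proposition \ref{prop:loop}(i) gives $[\tilde\sigma]=0$ and $[j]=0$. Let
\[
\zeta=\eta^2a^2\tau z_5,\qquad\tilde v=\nabla^\perp\zeta=O(\eta^3a),\qquad k=\eta^3a^2z_6 .
\]
If $\mathsf J$ is the matrix of $x\mapsto x^\perp$, then $\tilde v=\divv(\zeta\mathsf J)$. Using $\divv v=0$ we find
\begin{gather*}
D_t\tilde v+(\nabla v)\tilde v+\divv\tilde\sigma=\divv Y,\\
Y=\tilde\sigma+(D_t\zeta)\mathsf J+\zeta\big((\nabla v)\mathsf J-\mathsf J(\nabla v)^T\big)=O(a^2).
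\end{gather*}
Let $\tilde p=-k-\Delta^{-1}\divv\divv Y$. It is $O(a^2/\eta)$ by Lemma \ref{lem:nonlocal}. Define
\begin{gather*}
\bar v=v+\tilde v,\qquad\bar p=p+\tilde p,\qquad\bar R=R+\tilde\sigma+k\id-\tilde v\otimes\tilde v,\\
\bar\varphi=\varphi+j-\left(\tfrac12\abs{\tilde v}^2+\tfrac12\tr\bar R+\tilde p\right)\tilde v-\bar R\tilde v .
\end{gather*}
Lemma \ref{lem:identity} with $S=\tilde\sigma+k\id$ gives for this tuple
\begin{equation}\label{eq:mean}
\bar\sM=\nabla^\perp(\nu\partial_s\zeta+f_5),\qquad\bar\sE-\mu_q+\tilde v\cdot\bar\sM=\nu\partial_sk+f_6,
\end{equation}
where
\begin{gather*}
f_5=\Delta^{-1}\nabla^\perp\cdot\divv Y=O(a^2/\eta),\\
f_6=D_tk+\tilde\sigma:\nabla v-\tilde v\cdot\divv R+\divv j=O(a^2/\tau).
\end{gather*}
These are linear in $\zeta,k,\tilde\sigma,j$ with coefficients independent of $s$. Therefore $[f_5]=[f_6]=0$. This is where we use that the energy density and the flux are free variables of a linear system.

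\textbf{The wave.} Choose $F_\lambda\in\lambda^{-1}\Z^{2\times2}$ with $\abs{F_\lambda-F_0}\le2/\lambda$, and put
\[
\am=a(1+\eta^2z_3)^{1/2},\qquad\Phi=F_\lambda x+\eta^3z_4,\qquad F=\nabla\Phi=F_0+O(\eta^3).
\]
Let $\bar D=\nu\partial_s+D_t+\tilde v\cdot\nabla$ and $\nabla^\sharp=\nabla+\lambda\nabla_F$. The operator $\bar D$ maps $O(B)$ to $O(\nu B)$. We evaluate the functions of Proposition \ref{prop:loop} at
\[
\pp=(s,F,\theta),\qquad\dot\pp=\bar D\pp=O(\nu),\qquad A=\nabla\bar v=O(1/\tau).
\]
Then $U,P,d=O(1)$ and $r,P'=O(\nu)$. Write $U=\nabla_F^\perp\psi$ with $\av\psi=0$ and define
\begin{gather*}
w=\lambda^{-1}(\nabla^\sharp)^\perp(\am\psi)=\am U+O(\omega a),\\
\pi=\am^2P+\lambda^{-1}\am P',\qquad R_1=\lambda^{-1}\am r=O(\delta a^2),\\
\Sigma=w\otimes w+R_1,\qquad J=\left(\tfrac12\tr\Sigma+\pi\right)w+R_1w .
\end{gather*}
We have $\av w=0$, $\av\pi=0$ and
\begin{equation}\label{eq:moments}
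\av\Sigma=\am^2\bS(s,F,\theta)+O(\delta a^2),\qquad\av J=\am^3\bJ(s,F,\theta)+O(\delta a^3).
\end{equation}

\textbf{The fixed point problem.} Pick $s_i\in I_i$ and Gevrey functions $\chi_i(s)$ which vanish near $s_i$ and equal $1$ near the complement of $I_i$. Define $\cN(z)$ by
\begin{gather*}
\cN_1=z_1+\frac{(\av\Sigma-\bar R)^\circ}{\eta a^2},\quad\cN_2=z_2+\frac{\av J-\bar\varphi}{\eta a^3},\quad\cN_3=z_3-\frac{\tr(\av\Sigma-\bar R)}{\eta^2a^2},\\
(\cN_4)_i=-\frac{\chi_i(s)}{\eta^3\nu}\int_{s_i}^s\big(D_t+(\tilde v+\am d)\cdot\nabla\big)\Phi_i\,ds'\qquad(s_i\le s\le s_i+1),\\
\cN_5=-\frac{\partial_s^{-1}f_5}{\nu\eta^2a^2\tau},\qquad\cN_6=-\frac{\partial_s^{-1}f_6}{\nu\eta^3a^2}.
\end{gather*}

\begin{lemma}\label{lem:fixed}
There is $z=O(1)$ with $z-\cN(z)=O(\eta^M)$.
\end{lemma}
\begin{proof}
We first show that $z=O(1)$ implies $\cN(z)=O(\eta)$. By \eqref{eq:level}, \eqref{eq:par1} and \eqref{eq:moments}, with $\bS,\bJ$ evaluated at $(s,F_0,\theta)$,
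\begin{align*}
\av\Sigma^\circ&=a^2\bS^\circ+O(\eta^2a^2),&\bar R^\circ&=a^2(\bS^\circ+\eta z_1)+O(\eta^2a^2),\\
\av J&=a^3\bJ+O(\eta^2a^3),&\bar\varphi&=a^3(\bJ+\eta z_2)+O(\eta^2a^3),\\
\tr\av\Sigma&=a^2(1+\eta^2z_3)+O(\eta^3a^2),&\tr\bar R&=a^2+O(\eta^3a^2).
\end{align*}
This settles $\cN_1,\cN_2,\cN_3$. The integrand in $\cN_4$ is periodic in $x$ and $O(1/\tau)$. So is its gradient
\[
(D_t+\tilde v\cdot\nabla)F+F\nabla\bar v+\nabla(\am Fd).
\]
As $\nu\tau=\eta^{-4}$, we get $\cN_4,\nabla\cN_4=O(\eta)$. The bounds on $f_5,f_6$ give $\cN_5,\cN_6=O(\eta)$.

The same proof works if $z$ depends on an additional variable $\rho\in[0,1]$ and $\partial_\rho$ is added to the frame. Suppose that $z=O(1)$ and $z'-z=O(B)$ with $B\le1$. Then $z_\rho=z+\rho(z'-z)/B$ is $O(1)$ in the enlarged frame, and so
\[
\cN(z')-\cN(z)=\int_0^B\partial_\rho\cN(z_\rho)\,d\rho=O(\eta B).
\]
Hence the iterates $z^0=0$, $z^{m+1}=\cN(z^m)$ satisfy $z^{m+1}-z^m=O(\eta^{m+1})$ for $m\le M$. Take $z=z^M$. Only finitely many constants occur, so for small $\ell_0$ all arguments stay in the domains of the functions used.
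\end{proof}

We fix this $z$. By the definition of $\cN$ and \eqref{eq:mean},
\begin{equation}\label{eq:solved}
\bar R\approx\av\Sigma,\qquad\bar\varphi\approx\av J,\qquad\bar\sM\approx0,\qquad\bar\sE\approx\mu_q .
\end{equation}
Moreover $\mathsf e=\nu\eta^3\partial_s(z_4-\cN_4)\approx0$ satisfies
\begin{equation}\label{eq:phase}
\bar D\Phi_i+\am\,d\cdot\nabla\Phi_i=\mathsf e_i\qquad\text{for }s\notin I_i .
\end{equation}

\subsection{The oscillatory errors}

Fix a Gevrey function $\chi(t)$ which is $0$ for $t\le T/3$ and $1$ for $t\ge2T/3$. Let $\mathsf y(t)$ be $\varepsilon\chi(t)$ times the vector $(\pi,0)$ of half a period. For a function $g(x,t,s,y)$ put
\[
g^\sharp(x,t)=g\big(x,t,\nu t,\lambda\Phi(x,t,\nu t)+\mathsf y(t)\big).
\]
This is periodic in $x$ because $\lambda F_\lambda$ is an integer matrix. By Proposition \ref{prop:loop}(ii), all functions to which we apply this substitution are independent of $y_i$ for $s\in I_i$. For such functions \eqref{eq:phase} gives
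\begin{equation}\label{eq:chain}
\nabla g^\sharp=(\nabla^\sharp g)^\sharp,\qquad(\partial_t+\bar v^\sharp\cdot\nabla)g^\sharp=\big(D^\sharp g+\lambda\mathsf e\cdot\nabla_yg\big)^\sharp,
\end{equation}
where $D^\sharp=\bar D-\lambda\am\,d\cdot\nabla_F+\mathsf y'\cdot\nabla_y$. In view of Lemma \ref{lem:identity} we consider
\begin{align*}
f&=D^\sharp w+Aw+\nabla^\sharp\pi+\divv^\sharp(\Sigma-\av\Sigma),\\
h&=\tfrac12D^\sharp\tr(\Sigma-\av\Sigma)+(\Sigma-\av\Sigma):A-w\cdot\divv\bar R+\divv^\sharp(J-\av J).
\end{align*}
Both have zero mean in $y$.

\begin{lemma}\label{lem:cancel}
We have $f=O(a^2/\ell)$ and $h=O(a^3/\ell)$.
\end{lemma}
\begin{proof}
We use repeatedly that $\lambda\omega=1/\ell$, that $\nu\delta=\lambda a\delta^2\le a/\ell$, and that $\mathsf y'=O(a/\ell)$. By \eqref{eq:mu} and Lemma \ref{lem:calculus}(iii), $\mu_q=O(1)$, which is $O(a^3/\ell)$. Also $\divv\bar\varphi=O(a^3/\ell)$. So \eqref{eq:solved} gives
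\begin{equation}\label{eq:tke}
\tfrac12\bar D\tr\av\Sigma+\av\Sigma:A=O(a^3/\ell).
\end{equation}
By \eqref{eq:moments} this means $\bar D\am+\am\av{U\cdot AU}=O(a^2/\ell)$. Since $\bar DU=\dot\pp\cdot\partial_\pp U$, it follows that $\bar Dw+Aw=\am G+O(a^2/\ell)$. Hence
\[
f=\lambda\am^2\big((U-d)\cdot\nabla_FU+\nabla_FP\big)+\am\big(G+\divv_Fr+\nabla_FP'\big)+O(a^2/\ell).
\]
The brackets vanish by \eqref{eq:steady} and \eqref{eq:balanced}.

By \eqref{eq:tke} we also have $h=\frac12D^\sharp\tr\Sigma+\Sigma:A+\lambda\divv_FJ+O(a^3/\ell)$. We expand this using $\divv_Fw=O(\omega a)$ and $\frac12\bar D\tr R_1+R_1:A=O(\nu\delta a^2)$. The result is
\[
h=w\cdot f+\am^2\left(\tfrac12(U-d)\cdot\nabla_F\tr r+r:\nabla_FU\right)+O(a^3/\ell).
\]
The bracket vanishes by the second equation in \eqref{eq:balanced}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Set $f^0=f$ and $f^{m+1}=-\lambda^{-1}\divv_x\cR_Ff^m$. Then $\av{f^m}=0$ and $f^m=O(\omega^ma^2/\ell)$. Thus $R_2=-\lambda^{-1}\sum_{m<M}\cR_Ff^m$ is traceless and mean-free, and
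\[
R_2=O(\omega a^2),\qquad f+\divv^\sharp R_2=f^M\approx0 .
\]
The function $h+R_2:A$ is mean-free and $O(a^3/\ell)$. The same procedure with $\nabla_F\Delta_F^{-1}$ in place of $\cR_F$ gives
\[
j_2=O(\omega a^3),\qquad h+R_2:A+\divv^\sharp j_2\approx0 .
\]
Define
\[
v'=(\bar v+w)^\sharp,\quad p'=(\bar p+\pi)^\sharp,\quad R''=(R_1+R_2)^\sharp,\quad\varphi''=(j_2-R_2w)^\sharp .
\]
Then $v'-v=\nabla^\perp g$ with $g=(\zeta+\lambda^{-1}\am\psi)^\sharp$ and $\abs g\le Ca\ell\le C\ell^{1/2}$. In particular $v'$ is solenoidal and has constant mean.

Let $\cX'=\cX(v',\lambda^{-1},(\lambda a)^{-1})$. By \eqref{eq:chain} its members act on substituted functions through the fields
\[
\lambda^{-1}\nabla^\sharp,\qquad(\lambda a)^{-1}\big(D^\sharp+\lambda\mathsf e\cdot\nabla_y+w\cdot\nabla^\sharp\big).
\]
These preserve the independence of $y_i$ on $I_i$, and they are combinations of the members of $\cX$ with coefficients $O(1)$. By Lemma \ref{lem:calculus}(iii) the substitution turns bounds in $\cX$ into bounds in $\cX'$. Thus, in $\cX'$,
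\begin{equation}\label{eq:new}
v'=O(\tau^{-1/2}),\quad\nabla v'=O(\lambda a),\quad R''=O(\delta a^2),\quad\varphi''=O(\omega a^3),
\end{equation}
as well as $v'-v=O(a)$ and $p'-p=O(a^2/\eta)$.

Apply Lemma \ref{lem:identity} to $(\bar v,\bar p,\bar R,\bar\varphi)^\sharp$ and $(v',p',R'',\varphi'')$. The two increments in that lemma are $(\Sigma-\bar R+R_2)^\sharp$ and $(J-\bar\varphi+j_2)^\sharp$. By \eqref{eq:solved}, \eqref{eq:chain} and the choice of $R_2$ and $j_2$, the new tuple has $\sM\approx0$ and $\sE\approx\mu_q$ in $\cX'$.

The members of $\cX'$ are combinations of $\tau_{q+1}^{1/2}\nabla_{x,t}$ with coefficients $O(1)$ in $\cX'$. This follows from \eqref{eq:new}, $\ell_{q+1}^{1/4}\le\eta$ and $\tau_{q+1}\le\eta^2\tau$. Lemma \ref{lem:calculus}(ii) with the inner function $\tau_{q+1}^{-1/2}(x,t)$ and \eqref{eq:mu} now give $\mu_{q+1}-\mu_q=O(\ell^2)$, which is $O(\lambda^{-1})$. By Lemma \ref{lem:nonlocal}(ii), changing $R''$ and $\varphi''$ by $O(\lambda^{-1})$ yields a subsolution $(v',p',R',\varphi')$ with dissipation $\mu_{q+1}$. By \eqref{eq:par2} it still satisfies \eqref{eq:new}.

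We have $\cX(v',\ell_{q+1},\tau_{q+1})=\eta\cX'$. Each size in \eqref{eq:new} is at most $\eta$ times the one required at level $q+1$. So \eqref{eq:level} holds with $C=1$ once $\ell_0$ is small, and (i) is proved.

All operations used are local in $t$, except for one integration from $0$ to $t$ in Lemma \ref{lem:nonlocal}(ii). This gives (ii). For (iii), note that $\bar v$, $w$ and $\Phi$ do not depend on $\varepsilon$. Choose $t\geq2T/3$ with $\nu t\in I_2$. The phase $\lambda\Phi_1$ takes every value modulo $2\pi$. By Proposition \ref{prop:loop}(iii) the two velocities differ somewhere by at least $\frac a2\max\abs{W-W(\cdot+\pi)}-C\omega a$.
\end{proof}

\subsection{Conclusion}

\begin{lemma}\label{lem:limit}
Let $\ell_0$ be sufficiently small and let $(v_0,p_0,R_0,\varphi_0)$ be of level $0$. Then there are uncountably many weak solutions with dissipation $\mu$ which agree for $t\le T/3$, have $v\in\cC^{\beta'}(\T^2\times[0,T])$ for all $\beta'<\beta$, and satisfy
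\[
\|v-v_0\|_{\cC^0}\le Ca_1,\qquad\sup_t\|v(t)-v_0(t)\|_{H^{-1}}\le C\ell_0^{1/2}.
\]
\end{lemma}
\begin{proof}
Iterate Proposition \ref{prop:step} with any sequence $\varepsilon_q\in\{0,1\}$. By (i), $v_q$ and $p_q$ converge uniformly and the two estimates hold. As the $v_q$ are uniformly bounded, (i) also gives
\[
\abs{v_{q+1}-v_q}+\ell_{q+1}\abs{\nabla_{x,t}(v_{q+1}-v_q)}\le C'\ell_{q+1}^\beta
\]
with $C'$ independent of $q$. By interpolation $v_q$ converges in $\cC^{\beta'}$. Moreover $R_q\to0$, $\varphi_q\to0$ and $\mu_q\to\mu$ uniformly. Passing to the limit in \eqref{eq:linear} gives \eqref{eq:euler} and \eqref{eq:energy}.

By (ii) all limits agree for $t\le T/3$. If two sequences first differ at the index $q$, then by (i) and (iii) their limits have uniform distance at least $a_{q+1}/C-Ca_{q+2}$. This is positive for small $\ell_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
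By approximation we may assume that $\hat v$ is Gevrey. Take $a_*=\ell_0^{-b^2\beta}$, so that $a_1=(\ell_0/\ell_1)^{b\beta}$. The tuple
\[
\big(\hat v,\ 0,\ -\cR(\partial_t\hat v+\hat v\cdot\nabla\hat v),\ 0\big)
\]
is Gevrey, independent of $\ell_0$, and has $\sM=0$. By Lemma \ref{lem:calculus}(iii) and \eqref{eq:mu}, this tuple, $\nabla\hat v$, $\sE$ and $\mu_0$ are $O(1)$ in $\cX(\hat v,\ell_0/\eta_0,\tau_0/\eta_0)$. Lemma \ref{lem:nonlocal}(ii) gives a subsolution with dissipation $\mu_0$ which is $O(1)$ in this frame. As $\ell_0\to0$, we have $\eta_0\to0$, while all four sizes in \eqref{eq:level} for $q=0$ tend to infinity. So the subsolution is of level $0$ for small $\ell_0$, and Lemma \ref{lem:limit} applies.
\end{proof}

\section{The density result}\label{sec:density}

Here we start the iteration at an exact solution, which allows the first amplitude to be small.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
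Solenoidal trigonometric polynomials are dense among the continuous solenoidal fields. By \cite{BBZ}, the solution $(\hat v,\hat p)$ of \eqref{eq:euler} with analytic periodic initial data exists for all times and remains analytic in $x$, with radius bounded below on $[0,T]$. By the Cauchy--Kovalevskaya theorem it is analytic in $(x,t)$.

Take $\mu=0$ and $a_*=1$. As in the preceding proof, $(\hat v,\hat p,0,0)$ is of level $0$ for small $\ell_0$. Lemma \ref{lem:limit} provides uncountably many solutions with zero dissipation and common initial data. These data are within uniform distance $C\ell_0^{b\beta}$ of $\hat v(\cdot,0)$, and $\ell_0$ can be taken arbitrarily small.
\end{proof}

\end{document}
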